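\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\FP}{\mathbf{P}}
\newcommand{\Fk}{\mathbf{k}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CU}{\mathcal{U}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\eps}{\epsilon}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\la}{\lambda}
\newcommand{\de}{\delta}
\newcommand{\ga}{\gamma}
\newcommand{\ka}{\kappa}
\newcommand{\vs}{\varsigma}
\newcommand{\lv}{\langle v\rangle}
\newcommand{\lk}{\langle k\rangle}
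\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title[Stability of the kinetic Fourier flow]{Stability of the kinetic Fourier flow at small Knudsen number with a temperature difference of order one}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q20, 35B35, 35B40}
\keywords{Boltzmann equation, Fourier law, diffuse reflection, stationary solution, asymptotic stability}

\begin{abstract}
We consider a hard-sphere gas at small Knudsen number $\eps$ between two diffusely reflecting plates with temperatures $T_0$ and $T_1$ independent of $\eps$. We prove that the steady Boltzmann solution obeying the nonlinear Fourier law is asymptotically stable: perturbations of size at most $c\eps^{9/2}$ decay at the diffusive rate $e^{-c\eps t}$. For planar perturbations the two temperatures are arbitrary. For 3D perturbations of tangential period $L$, the product $L|T_1-T_0|$ has to lie below a constant independent of $\eps$. The proof combines (i) the reduction to one space dimension by the tangential Fourier transform and the Wiener algebra, (ii) a velocity weight that encodes Caflisch's decomposition, and (iii) a resolvent estimate which controls the convection of the background temperature.
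\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A gas conducting heat between a hot and a cold plate is the basic example of a stationary non-equilibrium state, cf.~\cite{EM,Sone}. When the Knudsen number $\eps$ is small, its temperature should solve the nonlinear Fourier equation. Esposito, Lebowitz and Marra \cite{ELM94,ELM95} constructed such Boltzmann solutions for a temperature difference that is small but independent of $\eps$.

For such a state to be observed, it has to be stable under the Boltzmann dynamics. For small $\eps$, the available stability theorems are of two kinds.
\begin{itemize}
\item The Knudsen number is fixed, and the temperature difference is small depending on it \cite{EGKM13,CZ}.
\item The Knudsen number tends to zero, and the temperature difference is $O(\eps)$ \cite{AEMN,EGKM18}.
\end{itemize}
In both cases the gas is near one global Maxwellian. To our knowledge, stability has been open for every nonzero temperature difference independent of $\eps$, even under planar perturbations. The obstacle is that convection of the background temperature produces a term of order one in the energy balance, whereas the fluid variables are dissipated only at order $\eps$.

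In this paper we prove stability in this regime. We start from the method that Duan, Liu, Strain and Yang \cite{DLSY} developed for the Couette flow between isothermal plates moving with speed $O(\eps)$.

\subsection{Problem}
Let $x=(\bar x,z)\in\Omega=(\R/L\Z)^2\times(0,1)$ and $v\in\R^3$. We study
\begin{equation}\label{be}
\pa_tF+v\cdot\na_xF=\frac1\eps Q(F,F),\qquad F|_{t=0}=F_{\rm in},
\end{equation}
with the symmetrized hard-sphere operator
\[
Q(F,G)=\frac12\int_{\R^3\times\mathbb S^2}|(v-v_*)\cdot\omega|\,(F'G_*'+G'F_*'-FG_*-GF_*)\,d\omega\,dv_*,
\]
where $v'=v-((v-v_*)\cdot\omega)\omega$ and $v_*'=v+v_*-v'$. Its gain part is denoted by $Q^+$. On the plate $z=i\in\{0,1\}$, with outward normal $n$, we impose diffuse reflection:
\begin{equation}\label{bc}
F|_{v\cdot n<0}=\frac{1}{2\pi T_i^2}e^{-\frac{|v|^2}{2T_i}}\int_{v_*\cdot n>0}F(v_*)\,|v_{*3}|\,dv_*.
\end{equation}
The Fourier profile and its local Maxwellian are
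\[
T(z)=\big((1-z)T_0^{3/2}+zT_1^{3/2}\big)^{2/3},\qquad M(z,v)=\frac{1}{T(2\pi T)^{3/2}}e^{-\frac{|v|^2}{2T}}.
\]
We prescribe the mass by
\begin{equation}\label{mass}
\int_{\Omega\times\R^3}(F-M)\,dx\,dv=0.
\end{equation}
This is no restriction, since multiplying $F$ by a constant only changes $\eps$. We put $\de=|T_1-T_0|$.

\subsection{Reformulation}
Let $\CL f=-2Q(M,f)=\nu f-\CK f$, where $\nu\sim\lv=(1+|v|^2)^{1/2}$. The transpose of $\CL$ is $\CL^*\varphi=M^{-1}\CL(M\varphi)$. To a function $f$ we attach the fluid variables
\[
\varrho=\int f\,dv,\quad u=T\int vf\,dv,\quad p=\frac13\int|v|^2f\,dv,\quad\theta=T(p-T\varrho),\quad s=\frac{5\theta}{2T}-p,
\]
and the projections
\[
\FP f=M\Big\{p+\frac{v\cdot u}{T}+\frac\theta T\Big(\frac{|v|^2}{2T}-\frac52\Big)\Big\},\qquad f^\perp=f-\FP f.
\]
Let $A=v\otimes v-\frac13|v|^2{\rm Id}$ and $B=\frac12v(|v|^2-5T)$. Define $\hat A,\hat B$ by
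\[
\CL^*\hat A=A,\qquad\CL^*\hat B=B,\qquad\FP(M\hat A)=0,\qquad\FP(M\hat B)=0.
\]
The viscosity and the heat conductivity are
\[
\mu=\frac1T\int MA_{13}\hat A_{13}\,dv,\qquad\ka=\frac1{T^2}\int MB_3\hat B_3\,dv.
\]
By scaling, both are positive multiples of $\sqrt T$. Thus $\ka T'$ is constant, which is the Fourier equation.

\subsubsection{Steady problem}
We look for a steady solution $F_{st}(z,v)=M+\eps G$. With $d(z)=\min\{z,1-z\}$, the correction will satisfy
\begin{equation}\label{adm}
G=F_1+\tilde G,\qquad|F_1(z)|_\infty\le C\de,\qquad|\tilde G(z)|_\infty\le C\big(\eps+\de e^{-\sigma d(z)/\eps}\big)
\end{equation}
in the norm \eqref{norm} below, for some $\sigma>0$. Here $F_1$ is independent of $\eps$, and
\begin{equation}\label{F1}
F_1^\perp=-T^{-2}T'M\hat B_3,\qquad\FP F_1\text{ is radial in }v.
\end{equation}

\subsubsection{Time-dependent problem}
Write $F=F_{st}+R$ and $R=\sum_kR_k(t,z,v)e^{ik\cdot\bar x}$, with $k\in\frac{2\pi}L\Z^2$. On the mode $k$ we set $\na=(ik_1,ik_2,\pa_z)$ and
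\[
\mathbf L_k=v\cdot\na+\eps^{-1}\CL-2Q(G,\cdot).
\]
Then each $R_k$ satisfies \eqref{bc} and
\begin{equation}\label{pert}
\pa_tR_k+\mathbf L_kR_k=\eps^{-1}\sum_{k'}Q(R_{k-k'},R_{k'}).
\end{equation}

\subsection{Main results}
For a large exponent $l$ we define
\begin{equation}\label{norm}
W=M+\eps^4\lv^{-2l},\qquad|f|_\infty=\sup_v\frac{\lv^3|f|}{\sqrt W},\qquad\|R\|_X=\sum_k\sup_z|R_k(z)|_\infty.
\end{equation}
Fix arbitrary numbers $0<T_*<T^*$ and $L^*>0$. The exponent $l$ depends only on $T_*$ and $T^*$. Solutions are mild solutions, that is, the equation is integrated along characteristics. The first theorem provides the state whose stability is at issue.

\begin{theorem}[The steady solution]\label{th1}
Let $T_0,T_1\in[T_*,T^*]$. For all sufficiently small $\eps$, the problem \eqref{be}, \eqref{bc}, \eqref{mass} has a steady solution $F_{st}(z,v)=M+\eps G\ge0$ satisfying \eqref{adm} and \eqref{F1}. In particular,
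\[
\|F_{st}-M\|_X\le C\eps,\qquad\frac12\int v_3|v|^2F_{st}\,dv=-\eps\ka T'+O(\eps^2).
\]
\end{theorem}

The second theorem is the main result.

\begin{theorem}[Stability of the steady solution]\label{th2}
There is $\de_0>0$, depending only on $T_*,T^*,L^*$, with the following property. For any $T_0,T_1\in[T_*,T^*]$ there are $\eps_0,c_0,C>0$ such that, if $0<\eps\le\eps_0$,
\begin{equation}\label{cond}
0<L\le L^*,\qquad L\,|T_1-T_0|\le\de_0,
\end{equation}
and $F_{\rm in}\ge0$ satisfies \eqref{mass} and $\|F_{\rm in}-F_{st}\|_X\le c_0\eps^{9/2}$, then \eqref{be}, \eqref{bc} has a global solution $F\ge0$ with
\begin{equation}\label{decay}
\|F(t)-F_{st}\|_X\le C\eps^{-5/2}e^{-c_0\eps t}\|F_{\rm in}-F_{st}\|_X,\qquad t\ge0.
\end{equation}
It is the only solution with $\sup_{t,x}|F-M|_\infty\le C\eps$.
\end{theorem}

\begin{remark}
Planar data have every period. Hence the Fourier flow is stable under planar perturbations for every pair of wall temperatures, however large their ratio. In a given 3D channel, it is stable under 3D perturbations for all temperature differences up to a constant independent of $\eps$.
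\end{remark}

\begin{remark}
We do not treat 3D perturbations when $L|T_1-T_0|$ is large. Formally, the thermal stresses of the ghost effect \cite{Sone} then compete with viscosity at leading order. We do not claim that the exponents $9/2$ and $5/2$ are optimal. The constants $\eps_0$ and $c_0$ come from a compactness argument and are not explicit.
\end{remark}

\subsection{Literature review}
We refer to \cite{EM} for a survey, and comment only on the closest work.
\begin{itemize}
\item For fixed Knudsen number, Arkeryd and Nouri \cite{AN} obtained $L^1$ steady solutions in a slab without smallness. Esposito, Guo, Kim and Marra \cite{EGKM13} proved existence and stability in bounded domains for nearly constant wall temperature. Chang and Zhong \cite{CZ} recently studied the 3D stability of the non-isothermal Couette flow, also at fixed Knudsen number.
\item For wall data of size $O(\eps)$ the limit is incompressible. Stability is proved in \cite{AEMN} for the B\'enard problem, in \cite{EGKM18} for general domains, and in \cite{DLSY} for the Couette flow.
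\item For wall data independent of $\eps$, steady solutions are constructed in \cite{ELM94,ELM95} in a slab, and by Esposito, Guo, Marra and Wu \cite{EGMW} in bounded domains. These papers assume a small temperature variation and do not prove dynamical stability.
\end{itemize}

\subsection{Strategies of the proof}
\begin{itemize}
\item The nonlinear scheme comes from \cite{DLSY}, which builds on \cite{DLSS} and on Guo's $L^2$--$L^\infty$ method \cite{Guo}. Since $F_{st}$ is planar, each Fourier mode solves a one-dimensional problem, for which passing from $L^2$ to $L^\infty$ costs only $\eps^{-1/2}$. Time norms are taken mode by mode and then summed in the Wiener algebra.
\item The temperature gradient produces a term growing like $|v|^3$. In \cite{DLSY}, the growth caused by shear is handled by Caflisch's decomposition \cite{Caf} into a Gaussian part and a small part with polynomial tail. The weight $W$ builds this decomposition into the norm. It imposes no restriction on $T_1/T_0$.
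\item The new step is the resolvent estimate of Proposition \ref{res}. We multiply the energy density by $T(z)$, as in the ballistic free energy of fluid mechanics \cite{FN}. The only term of order one is then $\int T^{-1}T'u_3\bar s\,dz$. For $k\ne0$ we show that at low time frequency the velocity gains a factor $\eps$. Here we use a test function built on the Stokes system, as in the steady analysis of \cite{EGMW}, and correct it by an adjoint Knudsen layer.
\item For $k=0$ no smallness is available. We absorb the convective term into a Lagrangian energy and classify the limits of approximate eigenfunctions. Sound waves are excluded by the boundary condition on the temperature, a qualitative form of the boundary damping in \cite{DGLM}. What remains is a nonlocal heat equation, which turns out to be stable for every temperature ratio.
\end{itemize}

\subsection{Notations}
We use the weight
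\[
\varpi=\frac TW\big(1+\eps^2(2z-1)\operatorname{sgn}v_3\big)
\]
and the velocity norms
\[
|f|_2^2=\int|f|^2\varpi\,dv,\qquad|f|_\nu=|\lv^{1/2}f|_2,\qquad|f|_*=|\lv^{-1/2}f|_2.
\]
Their $L^2_z$ norms are $\|f\|_2$, $\|f\|_\nu$ and $\|f\|_*$, and $\|f\|_\infty=\sup_x|f|_\infty$. Note that $|f|_\nu\lesssim|f|_\infty$. For functions of $z$ alone, $\|\cdot\|_2$ and $\|\cdot\|_\infty$ are the usual norms, and $\|\cdot\|_{-1}$ is dual to the norm $\|\na\cdot\|_2$ of the gradient on $H^1_0(0,1)$. The bracket $\langle f,\Psi\rangle=\iint f\bar\Psi\,dv\,dz$ carries no weight.

The parameter $\eps$ is always sufficiently small. Constants are independent of $\eps$, $k$, $L$ and the spectral parameter $\la$. The constants in \eqref{adm}, in Sections \ref{sE}--\ref{sK} and in the appendix depend only on $T_*,T^*,L^*$. The exponent $\sigma>0$ may be decreased finitely many times.

\subsection{Organization of the paper}
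Section \ref{sL} treats the linearized problem. The steady solution is constructed in Section \ref{sS}. Section \ref{sU} proves its stability and non-negativity. The estimates on the collision operator are collected in Appendix \ref{sA}.

\section{Linearized problem}\label{sL}

In this section $G(z,v)$ is any function satisfying \eqref{adm} and \eqref{F1}. When $k\ne0$ we assume \eqref{cond}, so that
\begin{equation}\label{small}
\lk\lesssim|k|,\qquad\de/\lk\le\de_0.
\end{equation}
When $k=0$, all data, sources and solutions are assumed to have zero integral over $(0,1)\times\R^3$.

Let $Y$ be the space of functions $R(z,v)$ with $\|R\|_\nu+\|v_3\pa_zR\|_*<\infty$ that satisfy \eqref{bc}. Their traces lie in $L^2(|v_3|W^{-1}dv)$.

\begin{proposition}\label{res}
If $\de_0$ is small, there are $c_0,C>0$ such that every solution $R\in Y$ of
\begin{equation}\label{re}
\la R+\mathbf L_kR=S,\qquad\re\la\ge-c_0\eps,
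\end{equation}
satisfies
\[
\|R\|_\nu\le C\CS,\qquad\text{where }\CS:=\eps^{-1}\|S\|_*+\eps^{-2}\|\FP S\|_2.
\]
\end{proposition}

The proof occupies Sections \ref{sE}--\ref{s0}. By \eqref{bc}, on each wall we can write $R=\alpha M+r$, where $r=0$ for incoming velocities and $\int r|v_3|\,dv=0$. Set
\begin{gather*}
|r|_\pa^2=\sum_{z=0,1}\int\frac{|r|^2|v_3|}W\,dv,\qquad D^2=\eps^{-2}\|R^\perp\|_\nu^2+\eps^{-1}|r|_\pa^2,\\
\CD^2=D^2+\eps^{-1}|\re\la|\,\|R\|_2^2+\CS^2.
\end{gather*}
Then $\|R\|_\nu\lesssim\|R\|_2+\eps D$.

Let $\varrho,u,p,\theta,s$ be the fluid variables of $R$, and let $\Sigma=\int AR\,dv$ and $q=\int BR\,dv$. The conservation laws read
\begin{equation}\label{cl}
\la\varrho+\na\cdot\frac uT=S_1,\qquad\la\frac uT+\na p+\na\cdot\Sigma=S_2,\qquad\frac32\la p+\na\cdot\Big(\frac52u+q\Big)=S_3.
\end{equation}
Since $s=\frac32p-\frac52T\varrho$, they imply
\begin{equation}\label{ent}
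\la s+\frac{5T'}{2T}u_3+\na\cdot q=S_4.
\end{equation}
Here $\|S_i\|_2\lesssim\eps^2\CS$ and $\|\Sigma\|_2+\|q\|_2\lesssim\eps D$. By \eqref{cl} and \eqref{bc}, $u_3\in H^1_0$.

For test functions that are $H^1$ in $z$ and grow at most like $\lv^{l-4}$, we have
\begin{equation}\label{weak}
\la\langle R,\Psi\rangle-\langle R,v\cdot\na\Psi\rangle+\Big[\int v_3R\bar\Psi\,dv\Big]_0^1+\frac1\eps\langle R,\CL^*\Psi\rangle=\langle2Q(G,R)+S,\Psi\rangle.
\end{equation}
By Lemma \ref{poly}, $\hat A$ and $\hat B$ have this growth. We shall use the vector of fluxes
\begin{equation}\label{V}
V=\int v_3(\hat A_{13},\hat A_{23},1,v_3,\hat B_3)R\,dv=\Big(\mu u_1,\mu u_2,\frac{u_3}T,p,\ka\theta\Big)+O(|R^\perp|_2).
\end{equation}
The corresponding moments of \eqref{re} give
\begin{equation}\label{V1}
\|V'\|_2\lesssim\CD+(|\la|+\lk)\|R\|_2.
\end{equation}
On the walls, $\alpha M$ contributes only to $V_4$, so the other components are $O(|r|_\pa)$ there. We also use the elementary inequality
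\begin{equation}\label{tr}
\|f\|_\infty\lesssim\lk^{1/2}\|f\|_2+\lk^{-1/2}\|f'\|_2,\qquad f\in H^1(0,1).
\end{equation}

\subsection{Energy estimate}\label{sE}

\begin{lemma}\label{en}
With $I=\int_0^1T^{-1}T'u_3\bar s\,dz$, it holds that
\[
\re\la\,\|R\|_2^2+c\eps D^2+\re I\le C\eps(\de^2+\eps)\|R\|_2^2+\|S\|_*\|R\|_\nu.
\]
\end{lemma}

\begin{proof}
Multiply \eqref{re} by $\varpi\bar R$, integrate, and take the real part. We use
\begin{equation}\label{MW}
0\le1-M/W\le\eps^2\lv^{-l}W^{-1/2}.
\end{equation}

\emph{Collision terms.} If $\FP g=0$, then $\int g\,\overline{\FP R}\,M^{-1}dv=0$. Hence \eqref{MW} gives
\[
\Big|\int g\,\overline{\FP R}\,\varpi\,dv\Big|\lesssim\eps^2|g|_*|R|_2.
\]
By Lemma \ref{col}, the term $\eps^{-1}\CL R$ therefore contributes at least $c\eps^{-1}\|R^\perp\|_\nu^2-C\eps^2D\|R\|_2$. The term $Q(G,R)$ contributes at most $C(\de+\eps)\|R\|_\nu(\eps D+\eps^2\|R\|_2)$ in absolute value.

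\emph{Boundary terms.} On a wall, $\varpi W/T$ equals $1+\eps^2$ for outgoing velocities and $1-\eps^2$ for incoming ones. Also $M^2/W$ is even in $v_3$. By \eqref{MW} and $\int r|v_3|\,dv=0$, the boundary terms are bounded below by
\[
c|r|_\pa^2+\sum_{z=0,1}\big(c\eps^2|\alpha|^2-C\eps^2|\alpha|\,|r|_\pa\big)\ge\frac c2|r|_\pa^2.
\]

\emph{Derivative of the weight.} It remains to consider $-\frac12\iint v_3\pa_z\varpi\,|R|^2$. We have
\[
\pa_z\frac TW=\frac{T'}W\Big\{1-\frac MW\Big(\frac{|v|^2}{2T}-\frac52\Big)\Big\}.
\]
For $|v|^2\ge C|\log\eps|$ one has $M/W\le\lv^{-2}$. Therefore
\begin{equation}\label{log}
|\pa_z\log W|\lesssim\de\min\{\lv^2,|\log\eps|\}.
\end{equation}
So the terms containing $R^\perp$ are bounded by $C(\de+\eps^2)\eps D\|R\|_2+C\eps^2|\log\eps|D^2$. In the term containing $|\FP R|^2$ we may replace $\varpi$ by $T/M$, with an error $O(\eps^2\|R\|_2^2)$. Under the probability measure $v_3^2M\,dv$, the variable $|v|^2/(2T)$ has mean and variance $5/2$. Hence
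\[
-\frac12\int v_3\frac{T'}M\Big(\frac72-\frac{|v|^2}{2T}\Big)|\FP R|^2dv=-\frac{T'}T\re\Big\{u_3\Big(\bar p-\frac{5\bar\theta}{2T}\Big)\Big\}=\frac{T'}T\re(u_3\bar s).
\]
Young's inequality completes the proof.
\end{proof}

\subsection{Macroscopic estimates}
We follow the test function method of \cite{EGKM13}. Let $p_0=\int_0^1p\,dz$ if $k=0$, and $p_0=0$ otherwise.

\begin{lemma}\label{mac}
With $b_0=(\eps+\eps^{1/2}\lk^{-1/2})\CD$, it holds that
\begin{align}
|\la|\,\|(u,\theta)\|_{-1}&\lesssim\|R\|_2+b_0,\label{m0}\\
\|(u,\theta)\|_2^2&\lesssim\big(\CD+(\de+\eps)\|R\|_2\big)\|(u,\theta)\|_{-1}+b_0(\|R\|_2+b_0),\label{m1}\\
\|p-p_0\|_2^2&\lesssim(\|u\|_2+b_0)(\|R\|_2+b_0).\label{m2}
\end{align}
If $k\ne0$ and $\de_0$ is small, then
\begin{equation}\label{m3}
\|R\|_2\lesssim(\lk^{-1}+\eps)\CD.
\end{equation}
\end{lemma}

\begin{proof}
Estimate \eqref{m0} follows directly from \eqref{cl}. Solve
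\[
-\Delta\varphi_\theta=\theta,\qquad-\Delta\varphi_u-\tfrac13\na(\na\cdot\varphi_u)=u,\qquad-\Delta\varphi_p=p-p_0.
\]
We impose zero Dirichlet data in the first two problems and zero Neumann data in the third, with $\int\varphi_p\,dz=0$ if $k=0$. In each case the energy estimate bounds $\lk\|\na\varphi\|_2$, and the equation then bounds $\varphi''$. With \eqref{tr} we get
\[
\lk\|\na\varphi\|_2+\|\na^2\varphi\|_2+\lk^{1/2}\|\na\varphi\|_\infty\lesssim\|R\|_2.
\]
In the first two cases we also have $\|\na\varphi\|_2\lesssim\|(u,\theta)\|_{-1}$.

Take $\Psi=B\cdot\na\varphi_\theta+A:\na\varphi_u$ in \eqref{weak}. Since
\[
\int v_iB_j\FP R\,dv=\tfrac52\theta\de_{ij},\qquad\int v_mA_{ij}\FP R\,dv=u_i\de_{jm}+u_j\de_{im}-\tfrac23u_m\de_{ij},
\]
the second term of \eqref{weak} equals
\[
\|(u,\theta)\|_2^2+O\big(\eps D\|R\|_2+\de\|R\|_2\|(u,\theta)\|_{-1}\big).
\]
The first term involves only $R^\perp$, so by \eqref{m0} it is $O(\eps D(\|R\|_2+b_0))$. The boundary term involves only $r$, because $\int v_3AM\,dv=0$ and $\int v_3BM\,dv=0$. It is therefore $O(\lk^{-1/2}|r|_\pa\|R\|_2)$. The collision and source terms are bounded by the first term on the right of \eqref{m1}. This proves \eqref{m1}.

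Testing the last equation of \eqref{cl} with $\la\varphi_p$ gives
\[
|\la|\,\|\na\varphi_p\|_2\lesssim\|R\|_2+\lk^{-1/2}|r|_\pa+\eps^2\CS.
\]
Now take $\Psi=v\cdot\na\varphi_p$ in \eqref{weak}. The collision terms vanish, and by the Neumann condition the boundary term involves only $r$. The second term is $\|p-p_0\|_2^2+O(\eps D\|R\|_2)$. This gives \eqref{m2}.

Finally let $k\ne0$, and put
\[
b=(\lk^{-1}+\eps)\CD+(\de+\eps)\lk^{-1}\|R\|_2,\qquad Z=\|R\|_2+b.
\]
Then $b_0\lesssim b$ and $\|(u,\theta)\|_{-1}\lesssim\lk^{-1}\|R\|_2$. So \eqref{m1} gives $\|(u,\theta)\|_2^2\lesssim bZ$, and \eqref{m2} gives $Z^2\lesssim b^{1/2}Z^{3/2}$. Thus $Z\lesssim b$, and \eqref{m3} follows from \eqref{small}.
\end{proof}

\subsection{$L^2$ estimate on the nonzero modes}\label{sK}
Inserting \eqref{m3} directly into $I$ would lose a factor $\eps^{-1}$. The next lemma recovers this factor.

\begin{lemma}\label{vel}
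Let $k\ne0$ and $\lk\le\eps^{-1}$, and let $\de_0,c_0$ be small. Then
\[
\|u\|_2\lesssim\CB:=\eps\CD+|\la|\lk^{-1}\|R\|_2.
\]
\end{lemma}

\begin{proof}
We may assume $|\la|\le\lk$, since otherwise the claim is trivial. By \eqref{m3}, $\lk\|R\|_2\lesssim\CD$.

\medskip\noindent\underline{\it Step 1. Pressure and shear stress.}
For $f\in L^2(0,1)$ there is $\chi\in(H^1_0)^3$ with
\begin{equation}\label{bog}
\na\cdot\chi=f,\qquad\lk\|\chi\|_2+\|\na\chi\|_2\lesssim\|f\|_2.
\end{equation}
Indeed, divide $(0,1)$ into intervals of length comparable to $\lk^{-1}$. On each of them let $\tilde f$ be a smooth bump with the same integral as $f$. Then take $\chi_3=\int_0^z(f-\tilde f)$ and $(\chi_1,\chi_2)=-ik\tilde f/|k|^2$.

Testing the momentum equation with $\chi$ for $f=p$ gives $\|p\|_2\lesssim\CB$. Its tangential components then give $\|\Sigma_{j3}'\|_2\lesssim\lk\CB$ for $j=1,2$. By \eqref{tr},
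\begin{equation}\label{str}
\|\Sigma_{j3}\|_\infty\lesssim\lk^{1/2}\CB.
\end{equation}

\medskip\noindent\underline{\it Step 2. Slip at the walls.}
By \eqref{V1} and \eqref{tr}, $\|V\|_\infty\lesssim\lk^{-1/2}\CD$. By \eqref{V}, $|R|_\nu\lesssim|V|+|R^\perp|_\nu$. Hence
\begin{equation}\label{lay}
\mathcal J:=\int_0^1e^{-\sigma d/\eps}|R|_\nu\,dz\lesssim\eps\|V\|_\infty+\eps^{1/2}\|R^\perp\|_\nu\lesssim\eps\lk^{-1/2}\CD.
\end{equation}
Fix $j\in\{1,2\}$. We apply Lemma \ref{poly}(ii) at $z=0$, after the reflection $v_3\mapsto-v_3$. It gives a constant $\beta$ and a function $K(y,v)$, odd in $v_j$, with $|K|\lesssim\lv^{l-4}e^{-2\sigma y}$ and
\[
-v_3\pa_yK+\CL^*|_{z=0}K=0,\qquad\hat A_{j3}+K(0,\cdot)+\beta v_j=0\quad\text{for }v_3<0.
\]
For $v_3>0$ the function $R(0,v)=\alpha M$ is even in $v_j$. Therefore
\[
V_j(0)=-\beta\Sigma_{j3}(0)-\int v_3K(0,v)R(0,v)\,dv.
\]
To bound the last integral, take $\Psi=\zeta(z)K(z/\eps,v)$ in \eqref{weak}, where the cutoff $\zeta$ equals $1$ near $0$ and vanishes near $1$. The terms of order $\eps^{-1}$ cancel, up to
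\[
\eps^{-1}\big|(\CL^*-\CL^*|_{z=0})K\big|\lesssim\frac z\eps e^{-2\sigma z/\eps}\lv^{l-3}\lesssim e^{-\sigma z/\eps}\lv^{l-3}.
\]
So the integral is $O(\lk\mathcal J+\|S\|_*)$. The other wall is treated in the same way. With \eqref{str} and \eqref{lay} we obtain
\begin{equation}\label{slip}
|V_j(0)|+|V_j(1)|\lesssim\lk^{1/2}\CB,\qquad j=1,2.
\end{equation}

\medskip\noindent\underline{\it Step 3. The adjoint Stokes problem.}
By the Lax--Milgram lemma and \eqref{bog}, we can solve
\begin{equation}\label{sto}
\frac{\bar\la}{\eps T}\phi-\na\cdot(\mu\na\phi)+\na\psi=u,\qquad\na\cdot\phi=0,\qquad\phi\in(H^1_0)^3.
\end{equation}
For small $c_0$, the real and imaginary parts of the energy identity give
\[
\eps^{-1}|\la|\,\|\phi\|_2^2+\|\na\phi\|_2^2\lesssim\|u\|_2\|\phi\|_2.
\]
Hence $\eps^{-1}|\la|\,\|\phi\|_2+\lk\|\na\phi\|_2\lesssim\|u\|_2$. Testing with \eqref{bog} for $f=\psi$ bounds $\lk\|\psi\|_2$. The tangential equations then bound $\phi_1''$ and $\phi_2''$, and the constraint bounds $\phi_3''$. Altogether,
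\begin{equation}\label{sto1}
\lk\|\psi\|_2+\lk\|\na\phi\|_2+\|\na^2\phi\|_2+\lk^{1/2}\|\na\phi\|_\infty\lesssim\|u\|_2.
\end{equation}

Take $\Psi=\eps^{-1}v\cdot\phi+\Psi_1$ in \eqref{weak}, with $\Psi_1=\hat A:\na\phi$. Since $v\cdot\na(v\cdot\phi)=A:\na\phi=\CL^*\Psi_1$, the singular terms cancel, and
\begin{multline}\label{key}
\frac\la\eps\int\frac uT\cdot\bar\phi\,dz-\langle R,v\cdot\na\Psi_1\rangle\\
=-\la\langle R^\perp,\Psi_1\rangle-\Big[\int v_3R\bar\Psi_1\,dv\Big]_0^1+2\langle Q(G,R),\Psi_1\rangle+\langle S,\Psi\rangle.
\end{multline}
Both $\hat A$ and $\pa_z\hat A$ are even in $v$. So the radial part of $\FP R$ does not contribute to the left side. By rotational symmetry and $\na\cdot\phi=0$,
\[
\langle R,v\cdot\na\Psi_1\rangle=\int u\cdot\overline{\na\cdot(\mu\na\phi)}\,dz+O\big(\de\|u\|_2\|\na\phi\|_2+\eps D\|u\|_2\big).
\]
On the right side of \eqref{key}, the first and last terms are $O(\CB\|u\|_2)$ by \eqref{sto1}. On the walls, the only nonzero entries of $\na\phi$ are $\phi_1'$ and $\phi_2'$. So by \eqref{slip} the boundary term is also $O(\CB\|u\|_2)$.

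For the collision term, let $g$ be the radial part of $\FP R$. By \eqref{F1}, $Q(F_1,g)$ is the sum of a radial function and an odd function. The tensor $\hat A$ is even. Its spherical means vanish, since they are traceless and rotation invariant. Hence
\[
\int\hat A\,Q(F_1,g)\,dv=0.
\]
By \eqref{adm} and Lemma \ref{col}, it follows that
\[
|\langle Q(G,R),\Psi_1\rangle|\lesssim\big(\de\|u\|_2+\eps D+\eps\|R\|_\nu\big)\|\na\phi\|_2+\mathcal J\|\na\phi\|_\infty.
\]
Finally, $u_3\in H^1_0$ and $\na\cdot u=T(S_1-\la\varrho)+T^{-1}T'u_3$, so
\[
\Big|\int u\cdot\overline{\na\psi}\,dz\Big|\lesssim\big(\eps^2\CS+|\la|\,\|R\|_2+\de\|u\|_2\big)\|\psi\|_2.
\]
We pair \eqref{sto} with $u$ and use \eqref{key}, \eqref{sto1} and \eqref{lay}. This gives
\[
\|u\|_2^2\lesssim\CB\|u\|_2+\de\lk^{-1}\|u\|_2^2.
\]
The last term is absorbed by \eqref{small}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{res} for $k\ne0$]
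We claim that
\begin{equation}\label{I}
|\re I|\lesssim(\de_0+\eps)\,\eps\CD^2.
\end{equation}
If $\lk\ge\eps^{-1}$, then $|I|\lesssim\eps^2\CD^2$ by \eqref{m3}. Let now $\lk\le\eps^{-1}$, so that $\|R\|_2\lesssim\CD/\lk$.

If $|\la|\le\eps\lk^2$, Lemma \ref{vel} gives $\|u\|_2\lesssim\eps\CD$. Hence $|I|\lesssim\de\lk^{-1}\eps\CD^2$.

If $|\la|\ge\eps\lk^2$, the first equation of \eqref{cl} and Lemma \ref{vel} give
\[
\|u_3\|_2+\|\na u_3\|_2\lesssim|\la|\,\|R\|_2+\eps\lk\CD\lesssim|\la|\,\CD/\lk.
\]
By \eqref{ent} and an integration by parts,
\[
\bar\la I=-\frac52\Big\|\frac{T'}Tu_3\Big\|_2^2+\int\na\Big(\frac{T'}Tu_3\Big)\cdot\bar q\,dz+\int\frac{T'}Tu_3\bar S_4\,dz.
\]
The first term on the right is real. We divide by $\bar\la$, take the real part, and use Lemma \ref{vel} again:
\[
|\re I|\lesssim\de^2\frac{|\re\la|}{|\la|^2}\Big(\eps^2\CD^2+\frac{|\la|^2}{\lk^2}\|R\|_2^2\Big)+\frac\de\lk\eps\CD^2\lesssim\Big(\frac{\de^2}{\lk^2}+\frac\de\lk\Big)\eps\CD^2.
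\]
This proves \eqref{I}.

Since $|\re\la|\le\re\la+2c_0\eps$, Lemma \ref{en}, \eqref{m3} and \eqref{I} yield
\[
\CD^2\lesssim(\de_0+c_0+\eps)\CD^2+\CS\CD.
\]
For small $\de_0$ and $c_0$ we conclude that $\|R\|_\nu\lesssim\CD\lesssim\CS$.
\end{proof}

\subsection{$L^2$ estimate on the zero mode}\label{s0}
Here $T_0,T_1$ are fixed, and $\de$ need not be small.

\begin{proof}[Proof of Proposition \ref{res} for $k=0$]
We proceed in three steps.

\medskip\noindent\underline{\it Step 1. The Lagrangian energy.}
Let $\xi=-T\int_0^z\varrho$. Since $R$ has zero mass, $\xi\in H^1_0$, and $\|\xi'\|_2\sim\|\varrho\|_2$. By \eqref{cl},
\begin{equation}\label{xi}
\|u_3-\la\xi\|_{H^1}\lesssim\eps^2\CS.
\end{equation}
Put $a=T'\xi/T$. We write $\la=2\re\la-\bar\la$ and use \eqref{ent} for $\overline{\la s}$. Integrating the term $a\bar q_3'$ by parts, we get
\[
\re I=\re\la\int\Big(2\re(a\bar s)+\frac52|a|^2\Big)dz+O(\eps\CD\|R\|_2).
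\]
By \eqref{MW},
\[
\|R\|_2^2=\int\Big(\frac35|p|^2+\frac{|u|^2}T+\frac25|s|^2\Big)dz+\|R^\perp\|_2^2+O(\eps^2\|R\|_2^2).
\]
Moreover $s+\frac52a=\frac32p+\frac52\xi'$. Completing the square gives
\[
\re\la\,\|R\|_2^2+\re I=\mathcal E\re\la+O(\eps\CD\|R\|_2),
\]
where
\[
\mathcal E=\int\Big(\frac35|p|^2+\frac{|u|^2}T+\frac25\Big|\frac32p+\frac52\xi'\Big|^2\Big)dz+\|R^\perp\|_2^2+O(\eps^2\|R\|_2^2)\sim\|R\|_2^2.
\]
For $\re\la\ge-\eps$, Lemma \ref{en} now implies
\begin{equation}\label{D0}
\CD\lesssim\|R\|_2+\CS.
\end{equation}
It therefore suffices to prove $\|R\|_2\lesssim\CS$.

\medskip\noindent\underline{\it Step 2. Frequencies much larger than $\eps$.}
Suppose that no choice of $\eps_0,c_0,C$ works. Then there is a sequence of solutions, whose index we omit, with
\[
\eps\to0,\qquad\liminf\eps^{-1}\re\la\ge0,\qquad\|R\|_2=1,\qquad\CS\to0.
\]
By \eqref{D0}, $\CD$ is bounded. So $\|R^\perp\|_\nu=O(\eps)$ and $|r|_\pa\to0$. We pass to subsequences freely.

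If $|\la|\to\infty$, then \eqref{m0}--\eqref{m2} show that $u$, $\theta$ and $p-p_0$ tend to zero in $L^2$. Since $\int(p/T-\theta/T^2)\,dz=0$, also $p_0\to0$. This contradicts $\|R\|_2=1$.

So we may assume $\la\to\la_0$. By \eqref{V1}, $V$ is bounded in $H^1$, and hence converges uniformly. By \eqref{V}, the fluid variables converge in $L^2$. Their limits, marked with a circle, do not all vanish, and
\[
u^\circ,\ \theta^\circ,\ \xi^\circ\in H^1_0,\qquad p^\circ\in H^1.
\]

If $\la_0\ne0$, then \eqref{cl} and \eqref{ent} give $u_1^\circ=u_2^\circ=0$ and
\[
\la_0\frac{u_3^\circ}T+\pa_zp^\circ=0,\qquad\frac35\la_0p^\circ+\pa_zu_3^\circ=0,\qquad\la_0\Big(\frac{5\theta^\circ}{2T}-p^\circ\Big)+\frac{5T'}{2T}u_3^\circ=0.
\]
The last identity at $z=0$ gives $p^\circ(0)=0$. So $(u_3^\circ,p^\circ)$ solves a linear ODE with zero initial value, and vanishes. Then $\theta^\circ=0$, a contradiction.

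Thus $\la_0=0$. It follows that $u_3^\circ=0$ and that $p^\circ$ is constant. By \eqref{cl} and \eqref{xi}, we have in $L^2$
\begin{equation}\label{slow}
\la\frac{u_j}T+\Sigma_{j3}'=o(\eps^2)\quad(j=1,2),\qquad\la\Big(\frac32p+\frac52\xi'\Big)+q_3'=o(\eps^2).
\end{equation}
If $|\la|/\eps\to\infty$, we divide by $\la$ and pass to the limit in distributions. This gives $u_j^\circ=0$ and $3p^\circ+5\pa_z\xi^\circ=0$. Since $\xi^\circ\in H^1_0$, we get $p^\circ=0$ and $\xi^\circ=0$. This is again a contradiction.

\medskip\noindent\underline{\it Step 3. Frequencies of order $\eps$.}
We are left with $\la/\eps\to\omega$, where $\re\omega\ge0$. Take the moments of \eqref{re} against $\hat A_{j3}$ and $\hat B_3$. By \eqref{adm}, $|\tilde G|_\infty\to0$ in $L^2_z$. So, with $R^\circ=\lim\FP R$, we have in distributions
\[
\eps^{-1}(\Sigma_{j3},q_3)\to\int(\hat A_{j3},\hat B_3)\big(2Q(F_1,R^\circ)-v_3\pa_zR^\circ\big)dv.
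\]
The right side is computed in Lemma \ref{law}. Dropping the circles, we obtain from \eqref{slow}
\begin{equation}\label{lim}
\omega\frac{u_j}T=(\mu u_j')',\qquad\omega\Big(\frac32p+\frac52\xi'\Big)=(\ka\theta)''.
\end{equation}
Testing the first equation with $u_j$ gives $u_j=0$.

For the second equation, put $y=\ka(\theta+T'\xi)/T\in H^1_0$. The definitions of $\xi$ and $\theta$ give $\xi'=y/\ka-p$. Integrating, we find $p=\int_0^1y/\ka\,dz$. Since $\ka T'$ is constant,
\[
(\ka\theta)'=(Ty)'-\ka T'\xi'=Ty'+\ka T'p,
\]
and the last term is constant. Hence \eqref{lim} becomes
\begin{equation}\label{heat}
\omega\Big(\frac{5y}{2\ka}-\int_0^1\frac y\ka\,dz\Big)=(Ty')'.
\end{equation}
If $\omega=0$, then $y=0$. Otherwise we multiply \eqref{heat} by $\bar y/\omega$, integrate, and use $\re(1/\omega)\ge0$:
\[
\frac52\int\frac{|y|^2}\ka\le\Big|\int\frac y\ka\Big|\,\Big|\int y\Big|\le\Big(\int\frac1\ka\int\ka\Big)^{1/2}\int\frac{|y|^2}\ka.
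\]
The function $\ka^3$ is affine and positive. If, say, $T_1\ge T_0$, then $z^{1/3}\ka(1)\le\ka(z)\le\ka(1)$. So, whatever the wall temperatures are,
\[
\int_0^1\frac{dz}\ka\int_0^1\ka\,dz\le\frac32<\frac{25}4.
\]
Thus $y=0$. Then $p$, $\xi$ and $\theta$ vanish as well. This last contradiction proves the proposition.
\end{proof}

\subsection{$L^\infty$ estimates and time decay}
Put $m=\lv^3W^{-1/2}$. The kernels $\Fk_\pm$, $\Fk_c$ and the parameters $\vs,N$ are defined in Appendix \ref{sA}.

\begin{lemma}\label{inf}
Fix $C_1>0$. Let $\ga\le1$, $b\ge0$, and let $f(t,x,v)\ge0$ be defined for $0\le t\le t_*$, with $H:=\sup_te^{\ga t}\|f\|_\infty<\infty$. Assume that $f$ satisfies \eqref{bc} with $\le$ in place of $=$, and that along characteristics
\[
\Big(\pa_t+v\cdot\na_x+\frac\nu\eps\Big)f\le\frac1\eps\int(\Fk_++\Fk_-)f(v_*)\,dv_*+e^{-\ga t}\frac\lv m(C_1H+b).
\]
There is $C_2$ such that the following hold, uniformly in $t_*$.
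\begin{itemize}
\item[(a)] If $\ga\le-C_2/\eps$, then $H\lesssim\|f(0)\|_\infty+\eps b$.
\item[(b)] If $f$ is independent of $\bar x$, then $H\lesssim\|f(0)\|_\infty+\eps b+\eps^{-1/2}\sup_te^{\ga t}\|f\|_2$.
\end{itemize}
\end{lemma}

\begin{proof}
In this proof $C$ is independent of $\vs$, $l$ and $N$. Let $h=e^{\ga t}mf$ and $\tilde\Fk=m(v)\Fk_c/m(v_*)$. This kernel is supported in $|v|,|v_*|\le N$ and bounded by a constant $C_N$. On its support $M\le W\le2M$. So Grad's bound \eqref{grad} gives $\int\tilde\Fk\,dv_*\le C$.

Choose $\nu_0>0$ with $\nu\ge2\nu_0\lv$, and let $\ga_-=\max\{-\ga,0\}$. By \eqref{log} and \eqref{Ks},
\[
\Big(\pa_t+v\cdot\na_x+\frac{\nu_0\lv}\eps+\ga_-\Big)h\le\frac1\eps\int\tilde\Fk h\,dv_*+\frac{C\lv}\eps(\vs H+\eps b).
\]
Let $t_b$ be the backward exit time. Let $J$ be the supremum, over times and wall points, of $\int_{v\cdot n>0}|v_3|m^{-1}h\,dv$. Integration along characteristics gives
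\begin{equation}\label{duh}
h\le a+Ce^{-\nu_0\lv t_b/\eps}J+\CU h,\qquad a=\|f(0)\|_\infty+C(\vs H+\eps b),
\end{equation}
where
\[
\CU h=\frac1\eps\int_0^{\min\{t,t_b\}}e^{-(\nu_0/\eps+\ga_-)\tau}\int\tilde\Fk(z-\tau v_3,v,v_*)\,h(t-\tau,x-\tau v,v_*)\,dv_*\,d\tau.
\]
Put $E=\sup_{t,x}\int\CU h\,dv$. For outgoing velocities on a wall, $t_b=1/|v_3|$. Hence \eqref{duh} gives $J\le Ca+Ce^{-\nu_0/\eps}J+CE$, and so $J\le C(a+E)$.

We substitute \eqref{duh} into itself once, using $\CU1\le C$ and $\CU^2h\le C_NE$. This gives $H\le Ca+C_NE$. Since $\vs$ is small,
\[
H\le C(\|f(0)\|_\infty+\eps b)+C_NE.
\]
For $\ga<0$ we have $E\le C_NH/(\eps\ga_-)$, which proves (a).

For (b), we use the Cauchy--Schwarz inequality and the one-dimensional substitution $v_3\mapsto z-\tau v_3$, whose Jacobian is $\tau$:
\[
E\le\frac{C_N}\eps\int_0^\infty e^{-\nu_0\tau/\eps}\tau^{-1/2}d\tau\;\sup_te^{\ga t}\|f\|_2\lesssim\eps^{-1/2}\sup_te^{\ga t}\|f\|_2.\qedhere
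\]
\end{proof}

With $c_0$ from Proposition \ref{res}, define
\[
[R]=\Big(\int_0^\infty e^{2c_0\eps t}\|R\|_\nu^2\,dt\Big)^{1/2}+\eps^{1/2}\sup_{t\ge0}e^{c_0\eps t}\|R\|_\infty.
\]

\begin{proposition}\label{lin}
If the right side of \eqref{linest} is finite, the problem $\pa_tR+\mathbf L_kR=S$, $R(0)=R_{\rm in}$, with the boundary condition \eqref{bc}, has a unique solution with $[R]<\infty$. Uniformly in $k$,
\begin{equation}\label{linest}
[R]\lesssim\eps^{-2}\|R_{\rm in}\|_\infty+\|e^{c_0\eps t}\CS(t)\|_{L^2_t}+\eps^{3/2}\sup_te^{c_0\eps t}\|\lv^{-1}S\|_\infty.
\end{equation}
\end{proposition}

\begin{proof}
The function $|R|$ does not depend on $\bar x$, and the phase $i(k_1v_1+k_2v_2)$ drops out of the inequality that it satisfies. By Lemma \ref{col}, both parts of Lemma \ref{inf} apply to $|R|$, with $b=\sup_te^{\ga t}\|\lv^{-1}S\|_\infty$.

This remains true if $\eps^{-1}\CK+2Q(G,\cdot)$ is multiplied by a parameter in $[0,1]$. When the parameter is zero, the problem is solved by characteristics, since successive reflections form a geometric series of ratio $O(e^{-\nu_0/\eps})$. Part (a) and the method of continuity thus give a unique solution with $e^{-C_2t/\eps}\|R\|_\infty$ bounded. The proof of Lemma \ref{en} and the bound $|I|\lesssim\|R\|_2^2$ give
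\begin{equation}\label{crude}
\frac d{dt}\|R\|_2^2+c\|R\|_\nu^2\lesssim\|R\|_2^2+\|S\|_*^2.
\end{equation}

Next consider $\la+\mathbf L_k$ as an operator from $Y$ to $\{\|S\|_*<\infty\}$, restricted to zero mass if $k=0$. By Proposition \ref{res} and the equation, it is bounded below, locally uniformly in $\re\la\ge-c_0\eps$. For large $\re\la$ its range is dense, as one sees from the Laplace transforms of the solutions with $S=0$. By the method of continuity it is invertible in the whole half-plane, and its inverse is holomorphic there.

If $R_{\rm in}=0$, the Paley--Wiener theorem and Proposition \ref{res} now give
\[
\big\|e^{c_0\eps t}\|R\|_\nu\big\|_{L^2_t}\lesssim\|e^{c_0\eps t}\CS\|_{L^2_t}.
\]
If $S=0$, we apply this bound to $\min\{t,1\}R$. Its source is $\mathbf 1_{t<1}R$, which is controlled by \eqref{crude}. This produces the term $\eps^{-2}\|R_{\rm in}\|_\infty$. By linearity, the first part of $[R]$ satisfies \eqref{linest}. By \eqref{crude}, so does $\sup_te^{c_0\eps t}\|R\|_2$. Lemma \ref{inf}(b) with $\ga=c_0\eps$ then bounds the second part.
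\end{proof}

\section{Steady problem}\label{sS}

In this section we prove Theorem \ref{th1}, except for non-negativity.

\subsection{The approximate solution}
As in \cite{ELM94}, we use a Hilbert expansion with Knudsen layers:
\begin{equation}\label{Fa}
F^a=M+\sum_{n=1}^{11}\eps^n\Big\{F_n(z,v)+\zeta(z)K_n^0\Big(\frac z\eps,v\Big)+\zeta(1-z)K_n^1\Big(\frac{1-z}\eps,v\Big)\Big\}+c^\eps M.
\end{equation}
The cutoff $\zeta$ equals $1$ near $0$. Its support is a subset of $[0,\frac12)$ so small that $T\ge\frac34T_i$ on the support of the $i$-th layer.

All terms will be invariant under orthogonal maps of $(v_1,v_2)$. They will satisfy
\begin{equation}\label{cls}
|\pa_z^jF_n|\le C\lv^{C}M,\qquad|K_n^i(y,v)|\le C\lv^{C}M(i,v)e^{-\sigma y},
\end{equation}
with $C=C(n,j)$. Bounds of this form are preserved by $Q$, because $M'M_*'=MM_*$. By Lemma \ref{poly}, they are preserved by the linear problems below.

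With $F_0=M$, the interior equations are
\begin{equation}\label{hil}
\CL F_n=-v_3\pa_zF_{n-1}+\sum_{i=1}^{n-1}Q(F_i,F_{n-i}).
\end{equation}
This equation determines $F_n^\perp$ provided that the fluxes $\int v_3(1,v,|v|^2)F_{n-1}\,dv$ are constant. For $n=1$ it gives $F_1^\perp$ as in \eqref{F1}, with the constant heat flux $-\ka T'$.

Suppose that all terms of index less than $n$ are known, as well as $F_n^\perp$, and that $\int B_3F_n^\perp\,dv$ is constant. We take $\FP F_n$ with zero velocity, with pressure
\[
p_n=c_n-\int v_3^2F_n^\perp\,dv,
\]
and with a temperature $\theta_n$ still to be chosen. All fluxes of $F_n$ are then constant, the tangential ones by symmetry. So $F_{n+1}^\perp$ is defined by \eqref{hil}. Lemma \ref{law} gives
\[
\int B_3F_{n+1}^\perp\,dv=-(\ka\theta_n)'+g_n(z),
\]
where $g_n$ is a known function, independent of $c_n$ and $\theta_n$. For $n=1$ we have also used that the radial term $Q(\FP F_1,\FP F_1)$ is orthogonal to $\hat B_3$. We therefore require $(\ka\theta_n)''=g_n'$.

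The boundary values of $\theta_n$ come from the layers. At $z=0$, use Lemma \ref{poly}(ii) to solve
\[
v_3\pa_yf+\CL|_{z=0}f=\sum_{i=1}^{n-1}Q(K_i^0,K_{n-i}^0)+2\sum_{\substack{i,j\ge0\\1\le i+j\le n-1}}\frac{y^j}{j!}Q\big(\pa_z^jF_i(0),K^0_{n-i-j}\big),
\]
with zero mass flux and incoming value $-F_n^\perp(0)$. By symmetry and the flux condition, the limit $f_\infty=\FP f_\infty$ has zero velocity. Let $K_n^0=f-f_\infty$, and let $\theta_n(0)$ be the temperature variable of $f_\infty$.

Then $F_n(0)+K_n^0(0)$ has zero mass flux, and its incoming part is a multiple of $M(0,\cdot)$. These two properties are equivalent to \eqref{bc}. The wall $z=1$ is treated in the same way, and this determines $\theta_n$.

Finally, choose $c_n$ so that
\[
\iint F_n\,dz\,dv+\iint(K^0_{n-1}+K^1_{n-1})\,dy\,dv=0,\qquad\text{where }K_0^i:=0.
\]
This closes the induction. We then choose $c^\eps=O(\eps^{12})$ so that $F^a$ satisfies \eqref{mass} exactly.

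The function $F^a$ satisfies \eqref{bc}. Hence its residual $E^a=v_3\pa_zF^a-\eps^{-1}Q(F^a,F^a)$ has zero mass. Taylor's formula and \eqref{cls} give $|E^a|\le C_j\eps^{11}\lv^{-j}$ for every $j$. Since $W^{-1/2}\le\eps^{-2}\lv^l$, we get
\begin{equation}\label{Ea}
\|E^a\|_\infty\lesssim\eps^9.
\end{equation}

The problems that determine $F_1$ and $K_1^i$ are linear, with data of size $O(\de)$. Also, on the support of the $i$-th layer, $M(i,v)/\sqrt{M(z,v)}$ has Gaussian decay in $v$. So $G^a=(F^a-M)/\eps$ satisfies \eqref{adm} and \eqref{F1}.

\subsection{The remainder}
We apply Proposition \ref{lin} with $G=G^a$ and $k=0$. Given $S(z,v)$ of zero mass, let $\tilde R$ be the solution with zero initial datum and source $\mathbf 1_{t<1}S$. Then $R=\int_0^\infty\tilde R\,dt$ has zero mass and satisfies \eqref{bc}, and
\[
\mathbf L_0R=S,\qquad\|R\|_\infty\lesssim\eps^{-7/2}\|\lv^{-1}S\|_\infty.
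\]
The function $F_{st}=F^a+R$ is a steady solution if $\mathbf L_0R=\eps^{-1}Q(R,R)-E^a$. By \eqref{Ea} and Lemma \ref{col}, the corresponding fixed point map preserves a ball of radius $C\eps^{11/2}$. Its Lipschitz constant on that ball is $O(\eps)$. We obtain a steady solution with
\begin{equation}\label{rem}
\|F_{st}-F^a\|_\infty\lesssim\eps^{11/2}.
\end{equation}
Hence $G=(F_{st}-M)/\eps$ satisfies \eqref{adm} and \eqref{F1}. The energy flux of $F_{st}$ is constant. Evaluating it at $z=\frac12$ gives $-\eps\ka T'+O(\eps^2)$.

\section{Unsteady problem}\label{sU}

\begin{proof}[Proof of Theorem \ref{th2}]
Let $G=(F_{st}-M)/\eps$, and define
\[
\CX(R)=\sum_k[R_k].
\]

\medskip\noindent\underline{\bf Step 1. Existence and decay.}
Given $R$ and $\tilde R$, let $S_k=\eps^{-1}\sum_{k'}Q(R_{k-k'},\tilde R_{k'})$. Then $\FP S_k=0$. By Lemma \ref{col},
\[
\|Q(f,g)\|_*\lesssim\|f\|_\infty\|g\|_\nu,\qquad\|\lv^{-1}Q(f,g)\|_\infty\lesssim\|f\|_\infty\|g\|_\infty.
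\]
We take the time norms first and sum over $k$ and $k'$ afterwards. This gives
\[
\sum_k\Big\{\eps^{-1}\big\|e^{c_0\eps t}\|S_k\|_*\big\|_{L^2_t}+\eps^{3/2}\sup_te^{c_0\eps t}\|\lv^{-1}S_k\|_\infty\Big\}\lesssim\eps^{-5/2}\CX(R)\CX(\tilde R).
\]
Let $\Phi(R)$ solve the linear problem whose source is the right side of \eqref{pert}, with initial datum $R_{\rm in}=F_{\rm in}-F_{st}$. By \eqref{mass}, the zero mode has zero mass. Proposition \ref{lin} gives
\begin{align*}
\CX(\Phi(R))&\le C\eps^{-2}\|R_{\rm in}\|_X+C\eps^{-5/2}\CX(R)^2,\\
\CX(\Phi(R)-\Phi(\tilde R))&\le C\eps^{-5/2}\big(\CX(R)+\CX(\tilde R)\big)\CX(R-\tilde R).
\end{align*}
If $\eps^{-9/2}\|R_{\rm in}\|_X$ is small, then $\Phi$ is a contraction on the ball $\CX(R)\le2C\eps^{-2}\|R_{\rm in}\|_X$. Its fixed point gives a solution satisfying \eqref{decay}. In particular $\|F-M\|_\infty\lesssim\eps$.

\medskip\noindent\underline{\bf Step 2. Uniqueness.}
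Let $\tilde F$ be another solution with $\|\tilde F-M\|_\infty\lesssim\eps$. We have
\[
Q(F,F)-Q(\tilde F,\tilde F)=Q(F+\tilde F,F-\tilde F).
\]
So Lemma \ref{inf}(a) applies to $|F-\tilde F|$, with $b=0$ and zero initial value. Hence $F=\tilde F$.

\medskip\noindent\underline{\bf Step 3. Non-negativity.}
Let $F_\pm=\max\{\pm F,0\}$, and let $\nu_F$ be the collision frequency of $F$. Along characteristics,
\[
(\pa_t+v\cdot\na_x+\eps^{-1}\nu_F)F_-\le2\eps^{-1}Q^+(F_+,F_-).
\]
Also, $F_-$ satisfies \eqref{bc} with $\le$. We have $F_+\le M+|F-M|$ and $|\nu_F-\nu|\lesssim\eps\lv$. By Lemma \ref{col}, Lemma \ref{inf}(a) applies to $F_-$ with $b=0$. Thus $F_-=0$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{th1}]
Since $M(i,v)\le Ce^{C|z-i||v|^2}M(z,v)$, the bounds \eqref{cls} give $\vartheta>0$ such that $F^a\ge M/2$ for $|v|\le\eps^{-\vartheta}$. Moreover $|F^a|\le Ce^{-c|v|^2}$. So $\|F^a_-\|_\infty$ is smaller than any power of $\eps$.

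Let $F_{\rm in}$ be the multiple of $F^a_+$ that satisfies \eqref{mass}. By \eqref{rem}, $\|F_{\rm in}-F_{st}\|_X\lesssim\eps^{11/2}$. This datum is planar, so we may choose $L$ satisfying \eqref{cond}. The proof above did not use the sign of $F_{st}$, and it gives a non-negative solution converging to $F_{st}$. Hence $F_{st}\ge0$.
\end{proof}

\appendix
\section{Estimates}\label{sA}

All estimates below are uniform for $T\in[T_*,T^*]$.

\subsection{The collision operator}
By the classical formula for hard spheres \cite{CIP}, the operator $\CK$ has the kernel $\Fk_+-\Fk_-$, where
\[
\Fk_+(v,v_*)=\frac{c_+}{|v-v_*|}\exp\Big(-\frac{(v\cdot(v-v_*))^2}{2T|v-v_*|^2}\Big),\qquad\Fk_-(v,v_*)=c_-|v-v_*|M(v).
\]
Here $c_\pm>0$ depend only on $T$, and $\Fk_+$ is the kernel of $2Q^+(M,\cdot)$. For $w=\lv^jM^{-1/2}$ with $j\in\{0,3\}$, Grad's bound reads
\begin{equation}\label{grad}
\lv\int(\Fk_++\Fk_-)\frac{w(v)}{w(v_*)}\,dv_*\le C,\qquad\langle v_*\rangle\int(\Fk_++\Fk_-)\frac{w(v)}{w(v_*)}\,dv\le C,
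\end{equation}
cf.~\cite{CIP,Guo}. We also recall the spectral gap
\[
\int\CL g\,\bar g\,M^{-1}dv\ge c\int\lv|g^\perp|^2M^{-1}dv.
\]

Split $\CK=\CK_c+\CK_s$ by restricting its kernel to the set
\[
\{|v|\le N,\ |v_*|\le N,\ |v-v_*|\ge1/N\}
\]
and to the complement of this set. Let $\Fk_c$ and $\Fk_s$ be the corresponding restrictions of $\Fk_++\Fk_-$. For polynomial weights, the next lemma is a version of estimates in \cite{AEP,GMM}.

\begin{lemma}\label{spl}
For each $\vs>0$ there is $j_0\ge6$ with the following property. Let $w=\lv^j$ with $j\ge j_0$, or let $w$ be as in \eqref{grad}. For all large $N$, depending on $w$,
\[
\int\Fk_s\frac{w(v)}{w(v_*)}\,dv_*\le\vs\lv,\qquad\int\Fk_s\frac{w(v)}{w(v_*)}\,dv\le\vs\langle v_*\rangle.
\]
\end{lemma}

\begin{proof}
When the free variable stays in a bounded set, both integrals tend to zero uniformly as $N\to\infty$. So it suffices to consider large values of that variable. For the Gaussian weights we use \eqref{grad}.

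For the polynomial weights, the contribution of $\Fk_-$ tends to zero. For $\Fk_+$, polar coordinates in $v-v_*$ give
\begin{align*}
\int\frac{\Fk_+\,dv_*}{\langle v_*\rangle^{j}}&=\frac{2\pi c_+}{|v|}\int_{-|v|}^{|v|}\int_0^\infty\frac{e^{-a^2/2T}\,r\,dr\,da}{(\lv^2-a^2+(r-a)^2)^{j/2}},\\
\int\Fk_+\lv^j\,dv&=\frac{2\pi c_+}{|v_*|}\int_{-|v_*|}^{|v_*|}\int_0^\infty e^{-(r-a)^2/2T}\big(\langle v_*\rangle^2-a^2+(r-a)^2\big)^{j/2}r\,dr\,da.
\end{align*}
In the first integral, the region $|a|\ge|v|^{1/2}$ is negligible, and we rescale $r$ by $|v|$. In the second we rescale $a$ by $|v_*|$, keeping $r-a$ fixed. At infinity, the two integrals are asymptotic to
\[
\frac{c'}{j-2}|v|^{1-j}\qquad\text{and}\qquad\frac{c'}{j+2}|v_*|^{j+1},\qquad c'=(2\pi)^{3/2}T^{1/2}c_+.
\]
It remains to choose $j_0$ with $c'/(j_0-2)\le\vs/2$.
\end{proof}

We now fix the parameters. First $\vs$ is chosen small, depending only on $T_*,T^*$. Then we put $l=j_0+4$, and take $N$ large. The upper bound on $\eps$ is chosen last.

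\begin{lemma}\label{col}
With $C$ independent of $\vs$, $l$ and $N$,
\begin{equation}\label{Ks}
\Big|\int\Fk_s|f|\,dv_*\Big|_*\le C\vs|f|_\nu,\qquad\Big|\lv^{-1}\int\Fk_s|f|\,dv_*\Big|_\infty\le C\vs|f|_\infty.
\end{equation}
Uniformly in $\eps$,
\begin{equation}\label{bil}
|Q(f,g)|_*\lesssim|f|_\nu|g|_\nu,\qquad|\lv^{-1}Q(f,g)|_\infty\lesssim|f|_\infty|g|_\infty,
\end{equation}
and the same holds for $Q^+$. If $\FP g=0$, then
\begin{equation}\label{coe}
\re\int\CL g\,\bar g\,\varpi\,dv\ge c|g|_\nu^2.
\end{equation}
\end{lemma}

\begin{proof}
Call a norm Gaussian if $W$ is replaced by $M$ in its definition, and polynomial if $W$ is replaced by $\lv^{-2l}$. Decompose $f=f_1+\eps^2f_2$, where $f_1$ is the restriction of $f$ to $\{M\ge\eps^4\lv^{-2l}\}$. The Gaussian norm of $f_1$ and the polynomial norm of $f_2$ are at most $\sqrt2$ times the norm of $f$. Conversely, the norm of any sum $g_1+\eps^2g_2$ is at most the Gaussian norm of $g_1$ plus the polynomial norm of $g_2$.

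In the Gaussian and in the polynomial norms, \eqref{Ks} follows from Lemma \ref{spl} and Schur's test. By the decomposition it holds as stated.

The estimates \eqref{bil} are classical in the Gaussian norms \cite{CIP,GPS} and in the polynomial $L^\infty$ norm \cite{AEP}. For the polynomial $L^2$ norm we use
\[
\langle v'\rangle^{l-1/2}|v-v_*|\lesssim\lv^{l+1/2}+\langle v_*\rangle^{l+1/2},
\]
together with Young's inequality $L^1\times L^2\to L^2$ for the gain operator with constant kernel \cite{ACG}. The loss term is elementary. Now apply the Gaussian estimate to $Q(f_1,g_1)$, and the polynomial estimate to the other three terms, each of which carries a factor $\eps^2$. This proves \eqref{bil}.

For \eqref{coe} we may replace $\varpi$ by $T/W$, with an error $O(\eps^2|g|_\nu^2)$. Let $g_N=\mathbf 1_{|v|\le N}g$. For $|v|\le N$ we have $W/M=1+O_N(\eps^4)$. Using \eqref{Ks} and its Gaussian version, we find
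\[
\re\int\frac{\CL g\,\bar g}W\,dv=\int_{|v|>N}\frac{\nu|g|^2}W\,dv+\int\frac{\CL g_N\,\bar g_N}M\,dv+O(\vs|g|_\nu^2),
\]
with a constant independent of $l$ and $N$. Since $\FP g=0$, the fluid variables of $g_N$ are bounded by
\[
C|g|_2\Big(\int_{|v|>N}\lv^4W\,dv\Big)^{1/2},
\]
which is at most $\vs|g|_2$ for large $N$. The spectral gap now gives \eqref{coe}.
\end{proof}

\subsection{Polynomial bounds and Knudsen layers}
Let $E_j$ be the space with norm $\sup_v\lv^{-j}|\varphi|$.

\begin{lemma}\label{poly}
Let $j\ge j_0$.
\begin{itemize}
\item[(i)] The operator $\varphi\mapsto\CL^*\varphi+M^{-1}\FP(M\varphi)$ is an isomorphism from $E_j$ to $E_{j+1}$. Its inverse depends smoothly on the parameters of the Maxwellian. In particular,
\[
|\hat A|+|\hat B|\lesssim\lv^{l-4},\qquad|\pa_z\hat A|+|\pa_z\hat B|\lesssim\de\lv^{l-4}.
\]
\item[(ii)] Fix $z$. Let $g\in E_j$, and let $|S(y,v)|\le C\lv^je^{-\sigma y}$ with $\FP(MS)=0$. The problem
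\[
v_3\pa_y\varphi+\CL^*\varphi=S\quad(y>0),\qquad\varphi(0,\cdot)|_{v_3>0}=g,\qquad\int v_3M\varphi\,dv=0
\]
has a solution with $|\varphi-\varphi_\infty|\le C\lv^je^{-\sigma'y}$, for some $\sigma'>0$ and some collision invariant $\varphi_\infty$. The solution can be chosen with the symmetries of the data in $(v_1,v_2)$.
\end{itemize}
\end{lemma}

\begin{proof}
In this proof $N$ may depend on $j$.

(i) For a right side in $E_{j+1}$, the spectral gap gives a unique solution $\varphi\in L^2(\lv M\,dv)$. It satisfies $(\nu-\CK_s^*)\varphi\in E_{j+1}$. By Lemma \ref{spl}, $\nu^{-1}\CK_s^*$ is a contraction both on $L^2(\lv M\,dv)$ and on $E_j$. Hence $\varphi\in E_j$. The formula
\[
\CL^*\varphi=\iint|(v-v_*)\cdot\omega|\,M_*\,(\varphi+\varphi_*-\varphi'-\varphi_*')\,d\omega\,dv_*
\]
shows that the operator is smooth in the density, velocity and temperature of $M$. So its inverse is smooth too.

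(ii) The theorem on the Milne problem for hard spheres \cite{BCN,GP}, see also \cite{ELM94}, provides a solution and a collision invariant $\varphi_\infty$ such that $K=\varphi-\varphi_\infty$ satisfies $\sqrt M|K|\le Ce^{-\sigma'y}$. The symmetries are obtained by averaging. To improve the velocity weight, write
\[
(v_3\pa_y+\nu)K-\CK_s^*K=S+\CK_c^*K.
\]
The right side and the incoming value are $O(\lv^je^{-\sigma'y})$. Decrease $\sigma'$ so that $\sigma'|v_3|\le\nu/2$. By Lemma \ref{spl}, the operator $(v_3\pa_y+\nu)^{-1}\CK_s^*$, with zero incoming value, is a contraction for both norms
\[
\sup e^{\sigma'y}\sqrt M|K|\qquad\text{and}\qquad\sup e^{\sigma'y}\lv^{-j}|K|.
\]
So $K$ is given by a Neumann series that converges in the second norm.
\end{proof}

\subsection{The linearized laws of Newton and Fourier}

\begin{lemma}\label{law}
Let $F_1$ satisfy \eqref{F1}. Let $f=\FP f$ have fluid variables in $H^1(0,1)$, with $u_3=0$. Then, for $j=1,2$,
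\[
\int(\hat A_{j3},\hat B_3)\big(2Q(F_1,f)-v_3\pa_zf\big)dv=-\big(\mu u_j',(\ka\theta)'\big).
\]
\end{lemma}

\begin{proof}
By linearity and density, we may take the fluid variables real and smooth. The function $Q(\FP F_1,f)$ is even in $v_3$, while $\hat A_{j3}$ and $\hat B_3$ are odd in $v_3$. So we may replace $F_1$ by $F_1^\perp$.

Let $\CM_\tau$ be the Maxwellian with density $T^{-1}+\tau\varrho$, velocity $\tau u$ and temperature $T_\tau=T+\tau\theta$. Let $\FP_\tau$ be its macroscopic projection. Define $G_\tau$ by
\[
2Q(\CM_\tau,G_\tau)=({\rm Id}-\FP_\tau)(v_3\pa_z\CM_\tau),\qquad\FP_\tau G_\tau=0.
\]
Then $G_0=F_1^\perp$, and $G_\tau$ is smooth in $\tau$ by Lemma \ref{poly}(i). The Chapman--Enskog formulas \cite{CIP}, whose coefficients do not depend on the density, give
\[
\int v_3v_jG_\tau\,dv=-\tau\mu(T_\tau)u_j',\qquad\frac12\int v_3|v|^2G_\tau\,dv=-\ka(T_\tau)T_\tau'+O(\tau^2).
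\]
The function $v_3\pa_zM$ has zero mass, momentum and energy. So $\FP_\tau(v_3\pa_zM)=0$ for all $\tau$. Differentiating the equation for $G_\tau$ at $\tau=0$, we obtain
\[
\CL\dot G=2Q(f,F_1^\perp)-(v_3\pa_zf)^\perp,\qquad\FP\dot G=0.
\]
Integration against $\hat A_{j3}$ and $\hat B_3$ turns the left side into $\int v_3v_j\dot G\,dv$ and $\frac12\int v_3|v|^2\dot G\,dv$. By the formulas above, these equal $-\mu u_j'$ and $-(\ka\theta)'$.
\end{proof}

\end{document}
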